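\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Fibres of word maps on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how large a fibre of a non-trivial word map on a fixed semisimple
algebraic group can be. When the Weyl group contains $-1$ we give the
exact answer: every fibre has codimension at least the rank, and every
such map is flat over the regular elements. For the remaining groups,
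including $SL_n$, we determine the least codimension to within a factor
of two.
\end{abstract}

\maketitle

\section{\bf Introduction}

A non-trivial element $w$ of the free group $F_r$ defines a map
$w:G^r\rightarrow G$ on any group $G$. If $G$ is a connected semisimple
algebraic group then this map is dominant, by a theorem of Borel
\cite{bor}, so its general fibre has codimension $\dim G$. However the
fibres of most interest are not general. The one over the identity is the
representation variety of the one relator group
$F_r/\langle\langle w\rangle\rangle$, and its dimension governs the
probability that random elements of a finite group of Lie type satisfy
the relation $w=1$. About this fibre, dominance only tells us that the
codimension is at least 1.

Much better estimates are available if they are allowed to depend on the
word. Larsen and Shalev \cite{ls} bound the fibres on finite simple
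groups, and their result corresponds to a codimension of at least
$\epsilon(w)\dim G$ for some $\epsilon(w)>0$. For classical groups of
degree $n$ and words of length $L$ which are short compared with $n$,
there are bounds of the shape $n^2/L$ in \cite{lsh} and \cite{ej}. The
dimensions of the components of $w^{-1}(1)$ are also studied by Gordeev,
Kunyavskii and Plotkin in \cite{gkp1}, in connection with the existence
of unipotent values.

Suppose instead that we fix $G$, of rank $\ell$, and let the word vary.
The estimates above then fade away as $w$ gets longer. Some loss is
unavoidable, because for large $N$ the equation $x^N=1$ holds on a
regular conjugacy class, which has codimension only $\ell$. Can a more
complicated word do worse than this? Could it even vanish on a
hypersurface in a group of large rank? We know of no earlier bound that
improves on Borel's for all words at once.

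In this paper we show that powers are the worst case whenever the Weyl
group $W$ of $G$ contains $-1$. This covers the types $A_1$, $B_\ell$,
$C_\ell$, $D_{2k}$, $E_7$, $E_8$, $F_4$ and $G_2$, in every
characteristic. For these groups Corollary \ref{fib} gives
\[\dim w^{-1}(g)\leq (r-1)\dim G+\dim C_G(g)-\ell\]
for all $w\neq 1$ and all $g\in G$, and this cannot be improved for any
semisimple $g$. In particular every fibre over a regular element is
either empty or of the expected dimension. The inequality comes from
Theorem \ref{main}, which says that the map from $G^r$ to the variety of
semisimple conjugacy classes induced by $w$ is surjective with
equidimensional fibres. For these types the surjectivity was already
known (see \cite{gkp2}), and what is new is the control of every fibre.

For the other types we fall short of the exact answer. The same
inequality holds with $\ell$ replaced by an integer $m\geq\ell/2$, which
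is $\lfloor n/2\rfloor$ for $SL_n$. Thus the least codimension always
lies between $\ell/2$ and $\ell$, and no non-trivial word vanishes on a
hypersurface unless the type is $A_1$ or possibly $A_2$.

Section 2 contains the background that we need. In Section 3 we pass a
torus through an arbitrary point of $G^r$ in such a way that the
conjugacy class of $w$ tends to infinity in every direction along this
torus. The mechanism is that a trace has a single dominant term, whose
coefficient is a product of non-zero matrix entries. This goes back to
Shalen's proof of the linearity of certain amalgams (\cite{sha}
Proposition 1.3), and the version for traces in $SL_2$ over an arbitrary
field is recorded in \cite{but} Proposition 5.1. With one matrix in place
of a word, Proposition \ref{fin} below is essentially Friedland's theorem
\cite{fr} on the multiplicative inverse eigenvalue problem. Section 4
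deduces the bounds on fibres. In Section 5 we apply them to the set of
non-free tuples in a compact Lie group and to the girth of random Cayley
graphs.

\section{\bf Conjugacy classes and principal minors}

\subsection{Notation}

Throughout $G$ is a non-trivial connected semisimple group over an
algebraically closed field $K$. We fix a maximal torus $T$ of dimension
$\ell$ and a Borel subgroup $B$ containing it. We write $X$ for the
character group of $T$ and $\Pi$ for the set of simple roots.

Let $Q$ be the affine variety whose coordinate ring is the algebra
$K[G]^G$ of class functions, and let $\pi:G\rightarrow Q$ be the natural
map. By \cite{st} Section 6 we have $Q\cong T/W$, so $Q$ is irreducible
of dimension $\ell$, and if $G$ is simply connected then $Q\cong\A^\ell$.
For $SL_n$ the map $\pi$ sends a matrix to its characteristic polynomial.

\begin{defn} \label{sdef}
Let $\sigma_0$ be the longest element of $W$ and let $n_0\in N_G(T)$
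represent it. The {\bf inverted torus} $S$ is the identity component of
$\{t\in T\,|\,n_0tn_0^{-1}=t^{-1}\}$, and we set $m=\dim S$.
\end{defn}

Thus $m$ is the dimension of the $(-1)$-eigenspace of $\sigma_0$, which
is the number of orbits of the involution $-\sigma_0$ on $\Pi$. Hence
$m\geq\ell/2$, and $S=T$ exactly when $-1\in W$. For a simple group we
have $m=\ell$ apart from the following cases:
\[m=\lceil\ell/2\rceil\mbox{ for }A_\ell,\qquad
m=\ell-1\mbox{ for }D_\ell\mbox{ with $\ell$ odd},\qquad
m=4\mbox{ for }E_6.\]

\subsection{Admissible elements}

For each $\alpha\in\Pi$ choose a positive multiple $\omega_\alpha\in X$
of the corresponding fundamental weight, and let $V_\alpha$ be the
irreducible representation with this highest weight. Write $P_\mu$ for
the projection of $V_\alpha$ onto its $\mu$-weight space along the other
weight spaces. If $\mu\in W\omega_\alpha$ then this weight space is a
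line, so there is a regular function $\Delta_\mu$ on $G$ with
$P_\mu gP_\mu=\Delta_\mu(g)P_\mu$.

\begin{defn}
An element $g\in G$ is {\bf admissible} if $\Delta_\mu(g)\neq 0$ for all
$\alpha\in\Pi$ and all $\mu\in W\omega_\alpha$.
\end{defn}

This is an open condition. For $SL_n$ we can take the $V_\alpha$ to be
the exterior powers of the standard representation, and it then says that
no principal minor of $g$ vanishes.

\begin{lem} \label{adm}
Every conjugacy class of $G$ contains an admissible element.
\end{lem}
\begin{proof}
If $\mu=\sigma\omega_\alpha$ then the $\mu$-weight line is preserved by
the Borel subgroup $\sigma B\sigma^{-1}$, so $\Delta_\mu$ has no zero on
this subgroup. Every conjugacy class meets every Borel subgroup, hence
$\Delta_\mu$ is non-zero on a non-empty open subset of the class. The
class is irreducible, so these finitely many open subsets have a common
point.
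\end{proof}

The next lemma will supply the dominant term in our traces.

\begin{lem} \label{wt}
Let $\nu$ be a non-zero homomorphism from $X$ to a totally ordered
abelian group. Then there are $\alpha\in\Pi$ and $\mu\in W\omega_\alpha$
such that $\nu(\mu)<0$ and $\nu(\mu)<\nu(\mu')$ for every other weight
$\mu'$ of $V_\alpha$.
\end{lem}
\begin{proof}
Put $\rho=\sum_{\alpha\in\Pi}\omega_\alpha$. The set of weights of each
$V_\alpha$ is invariant under $W$, so after composing $\nu$ with an
element of $W$ we can suppose that $\nu(\rho)\leq\nu(\sigma\rho)$ for all
$\sigma\in W$. The reflection in a simple root $\beta$ sends $\rho$ to
$\rho-k\beta$ for some $k>0$, and therefore $\nu(\beta)\leq 0$. The
simple roots generate a finite index subgroup of $X$ and an ordered group
is torsion free, so $\nu(\alpha)<0$ for some $\alpha\in\Pi$. We take
$\mu=\omega_\alpha$.

Any other weight of $V_\alpha$ has the form $\mu'=\mu-\gamma$, where
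$\gamma=\sum_\beta k_\beta\beta$ is non-zero and the $k_\beta$ are
non-negative integers. If $k_\alpha=0$ then $\gamma$ is orthogonal to
$\mu$ for a $W$-invariant inner product, so $\mu'$ is longer than $\mu$.
This is impossible because $\mu'$ lies in the convex hull of $W\mu$.
Hence $k_\alpha>0$ and $\nu(\mu')>\nu(\mu)$.

Finally $G$ acts on $V_\alpha$ with determinant 1, so the weights sum to
zero when counted with multiplicity. There are at least two of them since
$\mu\neq 0$, and thus the strict minimum $\nu(\mu)$ is negative.
\end{proof}

\section{\bf Tori on which a word is proper}

We first treat a word in one variable $t\in T$ in which $t^{-1}$ does not
appear.

\begin{prop} \label{fin}
If $L\geq 1$ and $c_1,\ldots ,c_L\in G$ are admissible then
\[f:T\rightarrow Q,\qquad f(t)=\pi(tc_1tc_2\cdots tc_L)\]
is a finite morphism.
\end{prop}
\begin{proof}
We must show that $K[T]$ is integral over its subalgebra $A=f^*K[Q]$. The
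integral closure of $A$ in $K(T)$ is the intersection of the valuation
rings of $K(T)$ that contain $A$ (\cite{mat} Theorem 10.4). So let $v$ be
a valuation of $K(T)$ which is non-negative on $A$, and hence zero on
$K^*$. As $K[T]$ is spanned by $X$, it is enough to show that the
restriction $\nu$ of $v$ to $X$ is zero.

If it is not, take $\alpha$ and $\mu$ from Lemma \ref{wt}. The element
$t$ acts on $V_\alpha$ as $\sum_{\mu'}\mu'(t)P_{\mu'}$, so $A$ contains
the function
\[\tr_{V_\alpha}(tc_1\cdots tc_L)=
\sum_{\mu_1,\ldots ,\mu_L}\mu_1(t)\cdots\mu_L(t)\,
\tr(P_{\mu_1}c_1\cdots P_{\mu_L}c_L),\]
where each $\mu_i$ runs over the weights of $V_\alpha$. The traces on the
right are constants. The term with $\mu_1=\cdots=\mu_L=\mu$ is
\[\Delta_\mu(c_1)\cdots\Delta_\mu(c_L)\,\mu(t)^L,\]
which by admissibility is non-zero and has valuation $L\nu(\mu)$. Every
other term has strictly greater valuation. Thus the sum has valuation
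$L\nu(\mu)<0$, which is a contradiction.
\end{proof}

On the torus $S$, inversion is the same as conjugation by a constant.
This lets us bring any word into the form above, and it costs nothing to
allow constants in the word as well. Let $x_1,\ldots ,x_r$ be a basis of
$F_r$.

\begin{defn} \label{red}
A {\bf reduced word map} is a map $w:G^r\rightarrow G$ of the form
\[w=y_1d_1y_2d_2\cdots y_Ld_L,\]
where $L\geq 1$, each $d_i$ is an element of $G$, each $y_i$ is one of
$x_1^{\pm 1},\ldots ,x_r^{\pm 1}$, and $y_{i+1}\neq y_i^{-1}$ for all $i$
modulo $L$. It is {\bf positive} if no $y_i$ is the inverse of a basis
element. We write $\pi_w=\pi\circ w$.
\end{defn}

Every non-trivial element of $F_r$ is conjugate to a cyclically reduced
word, and conjugate words give the same map $\pi_w$. So whatever we prove
about $\pi_w$ for reduced word maps applies to all non-trivial
$w\in F_r$.

\begin{thm} \label{slice}
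Let $w$ be a reduced word map and let $a=(a_1,\ldots ,a_r)$ be any point
of $G^r$. Then there is a morphism $\phi:S\rightarrow G^r$ such that
$\phi(1)=a$ and $\pi_w\circ\phi$ is finite. If $w$ is positive then the
same holds with $T$ in place of $S$.
\end{thm}
\begin{proof}
For $g=(g_1,\ldots ,g_r)\in G^r$, to be chosen below, set
\[\phi(s)=(a_1g_1sg_1^{-1},\ldots ,a_rg_rsg_r^{-1}),\]
so that $\phi(1)=a$. Because $s^{-1}=n_0sn_0^{-1}$ for $s\in S$, the
value at $\phi(s)$ of each letter $y$ has the form $p_y\,s\,q_y$, where
\[
\begin{array}{lll}
p_y=a_jg_j, & q_y=g_j^{-1} & \mbox{ if }y=x_j,\\[2pt]
p_y=g_jn_0, & q_y=n_0^{-1}g_j^{-1}a_j^{-1} & \mbox{ if }y=x_j^{-1}.
\end{array}
\]
Consequently $w(\phi(s))$ is conjugate to $sc_1sc_2\cdots sc_L$, with
$c_i=q_{y_i}d_ip_{y_{i+1}}$ and subscripts taken modulo $L$.

We claim that for each $i$, the open set of those $g\in G^r$ for which
$c_i$ is admissible is non-empty. As $y_{i+1}\neq y_i^{-1}$, there are
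three cases.

If $y_i=y_{i+1}=x_j$ then $c_i=g_j^{-1}(d_ia_j)g_j$. This runs over a
whole conjugacy class as $g_j$ varies, so Lemma \ref{adm} applies.

If $y_i=y_{i+1}=x_j^{-1}$ then $c_i=(g_jn_0)^{-1}(a_j^{-1}d_i)(g_jn_0)$
and Lemma \ref{adm} applies again.

Otherwise $y_i=x_j^{\pm 1}$ and $y_{i+1}=x_k^{\pm 1}$ with $j\neq k$. If
we fix $g_j$ and vary $g_k$ then $c_i$ runs over all of $G$, so it takes
an admissible value.

This proves the claim. Since $G^r$ is irreducible, some $g$ makes
$c_1,\ldots ,c_L$ admissible simultaneously. For this $g$ the map
$\pi_w\circ\phi$ is the restriction to the closed subgroup $S$ of the
finite morphism in Proposition \ref{fin}, and so it is finite. When $w$
is positive we never have to invert $s$, and the argument applies to all
$s\in T$.
\end{proof}

Note: It is important that nothing is assumed about the point $a$. Its
entries may satisfy any number of relations, including $w(a)=1$, and all
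the genericity we need comes from the conjugating elements $g_j$.

\section{\bf Dimensions of fibres}

A fibre of $\pi_w$ meets each of these tori in a finite set, and this
forces it to be small.

\begin{thm} \label{main}
Let $w$ be a non-trivial element of $F_r$ or a reduced word map.\\
(a) Every irreducible component of every fibre of $\pi_w$ has codimension
at least $m$ in $G^r$.\\
(b) If $-1\in W$, or if $w$ is positive, then $\pi_w$ is surjective and
all these components have codimension exactly $\ell$. If in addition $G$
is simply connected then $\pi_w$ is faithfully flat.
\end{thm}
\begin{proof}
Let $Z$ be a component of a fibre. Choose $a\in Z$ and take $\phi$ from
Theorem \ref{slice}. Then $\phi^{-1}(Z)$ contains 1 and lies in a fibre
of a finite morphism, so it has dimension zero. On the other hand it is
isomorphic to the intersection of $S\times Z$ with the graph of $\phi$.
As $G^r$ is smooth, this graph is locally defined in $S\times G^r$ by
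$r\dim G$ equations. Krull's principal ideal theorem now gives
\[0\geq\dim S+\dim Z-r\dim G,\]
which is (a).

Under either hypothesis of (b) we can use $T$ in place of $S$, so the
codimension of $Z$ is at least $\ell$. It is at most $\ell$ because
$\dim Q=\ell$. Moreover $\pi_w\circ\phi:T\rightarrow Q$ is a finite
morphism between irreducible varieties of the same dimension, so it is
onto and hence so is $\pi_w$. If $G$ is simply connected then $Q$ is
smooth. A morphism between smooth irreducible varieties is flat when all
its non-empty fibres have the expected dimension (\cite{mat} Theorem
23.1), which completes the proof.
\end{proof}

We can now return to the word map itself. Recall that $g\in G$ is regular
if its centraliser $C_G(g)$ has dimension $\ell$, and that the regular
elements form an open subset of $G$.

\begin{co} \label{fib}
For every non-trivial $w\in F_r$ and every $g\in w(G^r)$ we have
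\[\dim w^{-1}(g)\leq (r-1)\dim G+\dim C_G(g)-m.\]
If $-1\in W$ then $w:G^r\rightarrow G$ is flat over the set of regular
elements.
\end{co}
\begin{proof}
Let $C$ be the conjugacy class of $g$. The set $w^{-1}(C)$ is contained
in a fibre of $\pi_w$, so its dimension is at most $r\dim G-m$. The map
$w^{-1}(C)\rightarrow C$ is equivariant under conjugation, hence its
fibres are all isomorphic and
\[\dim w^{-1}(C)=\dim w^{-1}(g)+\dim G-\dim C_G(g).\]
This gives the inequality. If $m=\ell$ and $g$ is regular then it reads
$\dim w^{-1}(g)\leq (r-1)\dim G$. This is the expected dimension, so
flatness follows as in Theorem \ref{main}.
\end{proof}

\begin{ex} \label{pow}
We show that for any $G$ and any semisimple $g$, the number $m$ in
Corollary \ref{fib} cannot be replaced by anything larger than $\ell$. We
may assume that $g\in T$. Let $N$ be a large prime which is not the
characteristic of $K$. The solutions $t\in T$ of $t^N=g$ form a coset of
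the $N$-torsion subgroup of $T$. Each root maps this subgroup onto the
$N$th roots of unity, so it takes the value 1 on a proportion at most
$1/N$ of the coset. Thus some solution $t$ is regular. Its conjugates
under $C_G(g)$ are also $N$th roots of $g$, and they form a set of
dimension $\dim C_G(g)-\ell$. For $w=x_1^N$ we therefore obtain
\[\dim w^{-1}(g)\geq (r-1)\dim G+\dim C_G(g)-\ell.\]
\end{ex}

Hence the least codimension of a fibre of a non-trivial word map on $G$
lies between $m$ and $\ell$, and it equals $\ell$ when $-1\in W$.

\section{\bf Free subgroups and girth}

The case $g=1$ of Corollary \ref{fib} says that a representation variety
of nearly maximal dimension can only come from a free group.

\begin{co} \label{free}
If $\Gamma$ is a proper quotient of $F_r$ then
\[\dim\Hom(\Gamma,G)\leq r\dim G-m.\]
If $K$ is uncountable then every irreducible closed subset of $G^r$ of
codimension less than $m$ contains a tuple which freely generates a free
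group.
\end{co}
\begin{proof}
The variety $\Hom(\Gamma,G)$ lies in $w^{-1}(1)$ for any $w\neq 1$ in the
kernel of $F_r\rightarrow\Gamma$. For the second statement, each of the
countably many sets $w^{-1}(1)$ meets the given irreducible set in a
proper closed subset. Over an uncountable field these cannot cover it.
\end{proof}

Epstein showed in \cite{ep} that almost every tuple in a connected
non-soluble Lie group generates a free group. For compact groups we can
measure the exceptional set.

\begin{co}
Let $U$ be a compact connected semisimple Lie group with complexification
$G$. The set of tuples in $U^r$ which satisfy a non-trivial relation has
Hausdorff dimension between $r\dim U-\ell$ and $r\dim U-m$. In particular
this dimension is $r\dim U-\ell$ if $-1\in W$.
\end{co}
\begin{proof}
The group $U^r$ is the set of real points of a real form of $G^r$. So
$U^r\cap w^{-1}(1)$ is a real algebraic set whose dimension is at most
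the complex dimension of $w^{-1}(1)$. The upper bound follows because
there are only countably many words. For the lower bound, take the tuples
whose first entry is conjugate to a fixed regular element of finite
order.
\end{proof}

Now let $\mathbf G$ be a split semisimple group scheme over $\Z$, so that
$m$ depends only on its root system. Write $G_q$ for the quotient of
$\mathbf G(\F_q)$ by its intersection with the centre of
$\mathbf G(\overline{\F}_q)$. The girth of an $r$-tuple in $G_q$ is the
length of the shortest non-trivial word which vanishes on it. For fixed
$\mathbf G$ and $r\geq 2$, it was shown in \cite{ghssv} that a random
tuple has girth at least $(1-o(1))\log_{2r-1}q$ with probability tending
to 1. We can multiply this bound by $m$.

\begin{co}
Given $\mathbf G$ and $r\geq 2$, there is a constant $C$ such that any
non-trivial word of length $L$ vanishes on a proportion at most
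$CL^Cq^{-m}$ of the $r$-tuples in $G_q$. Consequently for each
$\epsilon>0$, a random $r$-tuple in $G_q$ has girth at least
$(m-\epsilon)\log_{2r-1}q$ with probability tending to 1 as
$q\rightarrow\infty$.
\end{co}
\begin{proof}
Fix a closed embedding of $\mathbf G$ in $SL_N$ over $\Z$ and let $z$ be
one of the boundedly many central elements of
$\mathbf G(\overline{\F}_q)$. The subset $w^{-1}(z)$ of $\A^{rN^2}$ is
defined by the equations of $\mathbf G^r$ together with $N^2$ equations
of degree at most $NL$. By B\'ezout's inequality (\cite{ful} Example
8.3.1) the degrees of its irreducible components have sum $O(L^{N^2})$,
where the implied constant depends only on the embedding and on $r$. By
Corollary \ref{fib} these components have dimension at most $r\dim G-m$.

An affine variety of dimension $d$ and degree $D$ has at most $Dq^d$
points with coordinates in $\F_q$ (\cite{cm} Lemma 2.1). Also
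$|\mathbf G(\F_q)|$ is at least a fixed positive multiple of
$q^{\dim G}$. This gives the first statement. On summing over the
non-trivial words of length at most $k$, we see that the girth is at most
$k$ with probability $O(k^C(2r-1)^kq^{-m})$. This tends to zero if
$k\leq (m-\epsilon)\log_{2r-1}q$.
\end{proof}

We end with the cases that remain open. For the types $A_\ell$ with
$\ell\geq 2$, $D_\ell$ with $\ell$ odd and $E_6$, we have not proved that
the fibres of $\pi_w$ have codimension $\ell$ unless $w$ is positive.
For $SL_3$ our general bound is no better than Borel's. The difficulty is
visible in the matrix $\mbox{diag}(z,z,z^{-2})$ with $z$ large: its
dominant eigenspace is a plane whereas that of its inverse is a line, so
a word involving both need not have a single dominant term in its trace.
It would be interesting to know whether Theorem \ref{main}(b) holds for
all non-trivial words in these types too. If so then every regular
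semisimple element of $SL_n(K)$ would be a value of every non-trivial
word.

\end{document}
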